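# Almost global existence for periodic pure capillary water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider two-dimensional, space-periodic water waves in infinite depth, with surface tension and no gravity. The best known lifespan for data of size $\varepsilon$ is $\varepsilon^{-2}$. The problem has no parameter with which to remove resonances, and exact resonances do occur. We prove that for almost every smooth profile $\phi$ and every $N$, the solution with datum $\varepsilon\phi$ exists and stays of size $\varepsilon$ for $|t|\le\varepsilon^{-N}$ once $\varepsilon$ is small. For all small smooth data we prove the lifespan $\varepsilon^{-3}$.

## 1. Introduction

After scaling, the period is $2\pi$ and the surface tension is $1$. The surface elevation $\eta$ and the surface potential $\psi$ solve

$$
\eta_t=G(\eta)\psi,\qquad 
\psi_t=\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}-\frac12\psi_x^2+\frac12(1+\eta_x^2)B^2 . \tag{1}
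$$

Here $G(\eta)$ is the infinite-depth Dirichlet–Neumann operator, and

$$
B=\frac{G(\eta)\psi+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x .
$$

Both right sides in (1) have mean zero, and we take $\eta,\psi$ of mean zero. We identify $(\eta,\psi)$ with the sequence

$$
u_n=\tfrac1{\sqrt2}\big(|n|^{1/4}\hat\eta(n)+i|n|^{-1/4}\hat\psi(n)\big),\qquad n\in\mathbb Z\setminus\{0\}.
$$

The space $h^s$ has norm $\|u\|_s^2=\sum|n|^{2s}|u_n|^2$ and corresponds to $H^{s+1/4}\times H^{s-1/4}$. We write (1) as $\dot u=X(u)$. Its linear part is $\dot u_n=-i\omega_nu_n$, with $\omega_n=|n|^{3/2}$.

### Previous results

Ifrim and Tataru [IT] proved that data of size $\varepsilon$ give solutions of (1) for times $c\varepsilon^{-2}$, on the line and on the circle; see also Ionescu and Pusateri [IP]. On the line, both papers use dispersive decay to obtain global solutions for localized data. There is no decay on the circle, and $\varepsilon^{-2}$ is still the bound recorded for (1) in Berti's 2026 ICM survey [Be].

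For related periodic problems the following is known.

- Gravity–capillary waves have lifespan $\varepsilon^{-2}$ for all values of the parameters (Berti, Feola and Franzoi [BFF]).
- Pure gravity waves in deep water have lifespan $\varepsilon^{-3}$ (Berti, Feola and Pusateri [BFP]; see also Wu [Wu]).
- With gravity $g>0$ and for *almost every* surface tension, the lifespan is $\varepsilon^{-N}$ for every $N$ (Berti and Delort [BD] for even data; Berti, Maspero and Murgante [BMM] in general).

The last result uses a parameter to avoid resonances. System (1) has no such parameter, and it is resonant already at order five:

$$
169=144+49+1+(-25),\qquad \omega_{169}=\omega_{144}+\omega_{49}+\omega_1+\omega_{-25}.
$$

### New results

**Theorem 1.** For every integer $N\ge1$ there are numbers $M,s_*$ and sets $\mathcal D_N(\gamma)\subset h^{s_*}$, increasing as $\gamma\downarrow0$, with the following properties.

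(a) For every $s_0\ge s_*$ and every sufficiently large $s$ there is $\varepsilon_0>0$ such that the following holds. If $0<\varepsilon\le\varepsilon_0$, $\|\phi\|_{s+4}\le1$ and $\phi\in\mathcal D_N(\varepsilon^{1/4})$, then the solution of (1) with $u(0)=\varepsilon\phi$ exists in $C([-\varepsilon^{-N},\varepsilon^{-N}];h^s)$. On this interval,

$$
\|u(t)\|_{s_0}\le2\varepsilon,\qquad 
\sum_n|n|^{2s_0}\,\big||u_n(t)|^2-|u_n(0)|^2\big|\le\varepsilon^{2+1/3}. \tag{2}
$$

(b) Fix all coordinates of $\phi\in h^{s_*}$ except $\phi_1,\dots,\phi_M$. The set of $(\phi_1,\dots,\phi_M)\in\mathbb C^M$ with $\max|\phi_m|\le R$ and $\phi\notin\mathcal D_N(\gamma)$ has Lebesgue measure at most $C_{N,R}\,\gamma$.

The sets are defined in (14) by a Diophantine condition that is linear in the $|\phi_n|^2$.

For example, let $\phi_n=c_ng_n$, where the $g_n$ are independent complex Gaussians and the $c_n\neq0$ decay faster than every power. By (b), almost surely $\phi\in\bigcup_\gamma\mathcal D_N(\gamma)$ for all $N$. Hence, **almost surely, the lifespan of the solution with datum $\varepsilon\phi$ grows faster than every power of $1/\varepsilon$.**

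**Theorem 2.** For every large $s_0$ and every sufficiently large $s$ there are $c,\varepsilon_0>0$ such that *every* datum with $\|u(0)\|_{s+4}\le\varepsilon\le\varepsilon_0$ gives a solution in $C([-c\varepsilon^{-3},c\varepsilon^{-3}];h^s)$, with $\|u(t)\|_{s_0}\le2\varepsilon$.

To my knowledge, Theorem 1 is the first almost global existence theorem for typical data of a periodic water wave problem without external parameters. Both theorems assume more derivatives of the datum than they control at size $\varepsilon$. I do not know whether the exceptional set in Theorem 1 is needed, and global existence remains open.

### Method and credit

The proof has four parts.

1. **High frequencies (§3).** While a fixed Sobolev norm stays small, $\|u\|_s$ grows at most like $t^{s/\rho}$, with $\rho$ as large as we wish. Any finite loss of derivatives then costs an arbitrarily small power of $\varepsilon$. The mechanism is the reduction to constant coefficients of [AB, BD]. We implement it by pairing the solution with WKB waves, without paradifferential calculus. Working with a low and a high norm is related to [BBGI].

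2. **Quartic integrability (§4).** Nontrivial four-wave resonances would give rational points on an elliptic curve, which a descent excludes. The first reduction is the $q$-class method [Ka].

3. **Twist (§5).** We compute the nonlinear frequency shifts. Their complex poles show that finitely many low modes suffice to detune all resonances of a given order.

4. **Approximate integrals (§6).** We build modified actions with these shifts in the denominators. Using the data as parameters goes back to Bourgain [Bo] and to the rational normal forms of Bernier, Faou and Grébert [BFG, BG]. We use reversibility in the classical way [Gi].

## 2. Preliminaries

We use three standard facts.

**Local theory** ([ABZ]; see [AM, IT, BMM] for the periodic setting). For large $s$, each datum in $h^s$ gives a unique solution in $C([-T_0,T_0];h^s)$, with $T_0$ bounded below in terms of its $h^s$ norm.

**Shape derivative** [La]. One has $d_\eta(G(\eta)\psi)[h]=-G(\eta)(Bh)-(Vh)_x$. The operator $G(\eta)$ is symmetric.

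**Hamiltonian structure** [CS]. Write $\langle\cdot\rangle$ for the mean over $\mathbb T$. Then $\dot u_n=-i\,\partial H/\partial\bar u_n$, where

$$
H=\big\langle\tfrac12\psi G(\eta)\psi+\sqrt{1+\eta_x^2}-1\big\rangle=\sum_{j\ge2}H_j .
$$

The first terms are $H_2=\sum\omega_n|u_n|^2$ and

$$
\begin{aligned}
H_3&=\tfrac12\big\langle\eta\,(\psi_x^2-(|D|\psi)^2)\big\rangle,\\
H_4&=\tfrac12\big\langle(\eta|D|\psi)\,|D|(\eta|D|\psi)-\eta^2\,|D|\psi\,|D|^2\psi\big\rangle-\tfrac18\langle\eta_x^4\rangle .
\end{aligned} \tag{3}
$$

The Hamiltonian is invariant under $(\eta(x),\psi(x))\mapsto(\eta(-x),-\psi(-x))$, that is, under $u_n\mapsto\bar u_n$. This map reverses time, so we only treat $t\ge0$.

For $p,a\ge0$, let $\mathcal A^p_a$ be the Banach algebra with norm $\sum(1+|n|)^pe^{a|n|}|\hat f(n)|$. On $\mathbb T^2$ we use the same definition with $|n|=|n_1|+|n_2|$.

**Lemma 3.** On a small ball of $(\mathcal A_a^{p+3})^2$, the functions $B$, $V$ and the right sides of (1) are bounded analytic maps into $\mathcal A^p_a$. On this ball, $G(\eta)-|D|$ has an integral kernel bounded in $\mathcal A_a^p(\mathbb T^2)$. The radius and the bounds are independent of $a$.

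*Proof.* Let $z(x)=x+i\eta(x)$. Let $F=\psi+i\theta$ be the trace of the complex velocity potential, so that $G(\eta)\psi=-\theta_x$. Plemelj's formula gives

$$
F(x)=\frac1{2\pi i}\,\mathrm{p.v.}\!\int_{\mathbb T}F(y)\cot\frac{z(x)-z(y)}2\,z'(y)\,dy+\text{const}.
$$

Put $\delta=\eta(x)-\eta(y)$ and $\tilde\delta=\delta\cot\frac{x-y}2$. The factor multiplying $F(y)$ equals $\cot\frac{x-y}2-2\partial_y\ell$, where

$$
\ell=\ell_1+i\ell_2=\log\Big(\cosh\frac\delta2+i\tilde\delta\,\frac{\sinh(\delta/2)}\delta\Big).
$$

Integrate by parts, take imaginary parts and differentiate. This gives

$$
(1-K_2)G(\eta)\psi=|D|\psi+K_1\psi_x,
$$

where $K_j$ has kernel $\pi^{-1}\partial_x\ell_j$.

The function $(e^{inx}-e^{iny})\cot\frac{x-y}2$ is a sum of $2|n|$ terms $\pm ie^{i(jx+ly)}$ with $|j|+|l|=|n|$. Hence $\delta$ and $\tilde\delta$ have $\mathcal A_a^{p+2}$ norm at most $2\|\eta\|_{\mathcal A_a^{p+3}}$. The $\ell_j$ are convergent power series in $\delta,\tilde\delta$ without constant term.

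Kernels in $\mathcal A^p_a(\mathbb T^2)$ form an algebra under composition and act boundedly on $\mathcal A_a^p(\mathbb T)$. The lemma now follows from the Neumann series for

$$
G(\eta)-|D|=(1-K_2)^{-1}(K_2|D|+K_1\partial_x).\qquad\blacksquare
$$

By Sobolev embedding, $X$ is analytic from a small ball of $h^{q+5}$ into $h^q$, for each $q\ge0$. Differentiating the equation, small solutions satisfy

$$
\|\partial_t^ju\|_q\le C\|u\|_{q+5j}. \tag{4}
$$

## 3. Slow growth of high Sobolev norms

**Proposition 4.** For each integer $\rho\ge1$ there are $s_1$ and $\delta_1>0$ with the following property. Let $s\ge s_1$, and let $u\in C([0,T];h^s)$ solve (1) with

$$
\sup_{[0,T]}\|u\|_{s_1}\le\delta_1,\qquad\|u(0)\|_{s+4}\le1 .
$$

Then $\sup_{[0,T]}\|u\|_s\le C_{s,\rho}(1+T)^{s/\rho}$.

*Proof.* Let $\mathcal N=1+\sup_{[0,T]}\|u\|_s$, and let $\Pi_\lambda$ project onto $\lambda\le|n|<2\lambda$. We prove that

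$$
\|\Pi_\lambda u(t)\|_s\le C\lambda^{-1/8}\mathcal N\qquad\text{for }\lambda\ge\lambda_1:=C_0(1+T)^{1/\rho}, \tag{5}
$$

where $C_0$ is large and $C$ does not depend on $C_0$. Dyadic summation then gives $\mathcal N\le1+\lambda_1^s+C\lambda_1^{-1/8}\mathcal N$, which implies the proposition.

Below, $\|\cdot\|$ is the $L^2$ norm. Constants may depend on $s$, but $s_1$ and $\delta_1$ depend only on $\rho$.

**Step 1. Linearization at the low frequencies.** Put $\Lambda=\lambda^{1-1/(8s+32)}$, so that

$$
\Lambda^{-q}\le\lambda^{-q+1/8}\qquad(0\le q\le s+4).
$$

Write $u=u^\flat+w$, where $u^\flat$ contains the modes $|n|\le\Lambda$. In the rest of this proof, $\eta,G,B,V$ are evaluated at $u^\flat$. Set

$$
\mathrm D=\partial_t+V\partial_x,\qquad \mathfrak c=(1+\eta_x^2)^{-3/2},\qquad \mathfrak a=\mathrm DB .
$$

Call a function *$p$-bounded* if it and its first $p$ time derivatives are bounded in $\mathcal A^p_{1/\Lambda}$, uniformly in $t$ and $\lambda$. By (4) and Lemma 3, for any given $p$, the functions $u^\flat,X(u^\flat),B,V,\mathfrak c,\mathfrak a$ are $p$-bounded if $s_1$ is large and $\delta_1$ is small.

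Let $(w^1,w^2)$ be the $(\eta,\psi)$ components of $w$. Introduce the good unknown $W=(h,f)=(w^1,w^2-Bw^1)$. Then

$$
\lambda^{1/2}\|h\|+\|f\|\le C\lambda^{-s+3/8}\mathcal N,\qquad \|W(0)\|\le C\lambda^{-s-3}. \tag{6}
$$

The shape derivative formula gives $W_t=\mathcal MW+F_1+F_2$, with

$$
\mathcal M(h,f)=\big(Gf-(Vh)_x,\ (\mathfrak ch_x)_x-Vf_x-\mathfrak ah\big).
$$

Here $F_1$ and $F_2$ are obtained by applying the same good-unknown map to

$$
X(u)-X(u^\flat)-dX(u^\flat)w\qquad\text{and}\qquad X(u^\flat)-\partial_tu^\flat .
$$

Thus $F_2$ is bounded in $\mathcal A^0_{1/\Lambda}$. For $s_1\ge\rho+11$, Lemma 3 gives

$$
\|F_1\|\le C\|w\|_4^2\le C\Lambda^{4-s_1}\Lambda^{4-s}\mathcal N\le C\lambda^{-s-\rho-2}\mathcal N. \tag{7}
$$

Define the bilinear form $\Omega(W,W')=\int(hf'-fh')\,dx$. Integration by parts shows that

$$
\Omega(\mathcal MW,W')+\Omega(W,\mathcal MW')=0. \tag{8}
$$

**Step 2. WKB waves.** Let $n\in[\lambda/4,8\lambda]$ be an integer, and let $\nu=\pm\sqrt n$. We seek approximate solutions of $e_t=\mathcal Me$ of the form

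$$
e_\nu=(g_x,i\mathrm Dg)=(iS_x,-\mathrm DS)\,g,\qquad g=e^{iS},
$$

$$
S=\nu^2x+\sum_{j=0}^{2\rho+9}\Big(\nu^{3-j}\int_0^tm_j(t')\,dt'+\nu^{2-j}\beta_j(t,x)\Big),
$$

where the $\beta_j$ are periodic with mean zero. Write $e_\nu^2$ for the second component. Direct substitution gives

$$
(\partial_t-\mathcal M)e_\nu=-\big((G+i\partial_x)e_\nu^2,\ iQg\big),
$$

$$
Q=(\mathrm DS)^2-\mathfrak cS_x^3-i\mathrm D^2S+\mathfrak c(S_{xxx}+3iS_xS_{xx})+\mathfrak c_x(S_{xx}+iS_x^2)-\mathfrak aS_x .
$$

Put $\chi=x+\beta_0$. The coefficient of $\nu^6$ in $Q$ is $m_0^2-\mathfrak c\chi_x^3$. It vanishes if $\chi$ is normalized arclength:

$$
\chi_x=\frac{\sqrt{1+\eta_x^2}}{\langle\sqrt{1+\eta_x^2}\rangle},\qquad m_0=\big\langle\sqrt{1+\eta_x^2}\big\rangle^{-3/2}.
$$

For $j\ge1$, the coefficient of $\nu^{6-j}$ is

$$
2m_0m_j-3\mathfrak c\chi_x^2\,\partial_x\beta_j-q_j,
$$

where $q_j$ is a differential polynomial in $V,\mathfrak c,\mathfrak a$ and the earlier $m_i,\beta_i$. Divide by $\mathfrak c\chi_x^2=1+O(\delta_1)$. Taking the mean determines $m_j$, and integrating in $x$ determines $\beta_j$. Since $q_1=-2m_0\mathrm D\chi$, both $\beta_0$ and $\beta_1$ are real.

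The construction uses a number of derivatives that depends only on $\rho$. We may therefore assume that all $m_j,\beta_j$ are $4$-bounded, and that $|\chi_x-1|\le1/4$ on the strip $|\operatorname{Im}x|\le1/\Lambda$. Then $|Q|\le C\lambda^{-\rho-2}$.

Let $E_\nu(t)=\exp\big(i\sum_j\nu^{3-j}\int_0^tm_j\big)$. For real $x$ we have $|g|\approx|E_\nu|$ and $|e_\nu|\le C\lambda^{3/2}|E_\nu|$. On the strip, $\operatorname{Re}S_x\ge\lambda/8$, so

$$
|e_\nu(t,x+i/\Lambda)|\le C\lambda^{3/2}e^{-\lambda/(8\Lambda)}|E_\nu|. \tag{9}
$$

Note that $\lambda/\Lambda$ is a positive power of $\lambda$. Shifting contours, the part of $e_\nu$ with frequencies in $(-\infty,\lambda/16]$ is $O(\lambda^{-\infty}|E_\nu|)$ in $H^1$. The operator $|D|+i\partial_x$ annihilates positive frequencies, and the kernel of $G-|D|$ is bounded in $\mathcal A_0^{\rho+4}$. Hence

$$
\|(\partial_t-\mathcal M)e_\nu\|\le C\lambda^{-\rho-2}|E_\nu|. \tag{10}
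$$

The $m_j$ may be complex, so we must bound $E_\nu$. We have

$$
|\Omega(e_\nu,\bar e_\nu)|=2\Big|\int\operatorname{Re}(S_x\overline{\mathrm DS})\,|g|^2dx\Big|\approx\lambda^{5/2}|E_\nu|^2 .
$$

By (8) and (10), the logarithmic derivative of this quantity is $O(\lambda^{-\rho-3})$. Since $T\le\lambda^\rho$, we get $|E_\nu|\approx1$ on $[0,T]$.

**Step 3. The pairings stay small.** Let $z_\nu=\Omega(W,e_\nu)$. By (8),

$$
\dot z_\nu=\Omega(F_1,e_\nu)+\Omega(F_2,e_\nu)+\Omega\big(W,(\partial_t-\mathcal M)e_\nu\big).
$$

The middle term is $O(\lambda^{-\infty})$, by (9) and a contour shift. Using (6), (7), (10) and $T\le\lambda^\rho$, we obtain

$$
|z_\nu(t)|\le C\lambda^{-s}\mathcal N. \tag{11}
$$

**Step 4. The pairings control $\Pi_\lambda W$.** Fix $t$, and put $\mathbf w=(\lambda^{1/2}h,f)$. Then

$$
-\frac{z_\nu}{nE_\nu}=\int(a_\nu+a'_\nu)\cdot\mathbf w\;e^{in\chi+i\nu\beta_1}dx,\qquad a_\nu=e^{i\beta_2}\big(m_0\nu\lambda^{-1/2},\,i\chi_x\big).
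$$

Treating $n$ as a continuous variable, $|\partial_n^ja'_\nu|\le C_j\lambda^{-j-1/2}$.

Choose $0\le\varphi\in C_c^\infty(1/4,8)$ with $\varphi=1$ on $[1/2,4]$. We compare

$$
\Sigma=\sum_{n,\pm}\varphi(n/\lambda)\Big|\frac{z_\nu}{nE_\nu}\Big|^2,\qquad
\Sigma_0=\sum_{n,\pm}\varphi(n/\lambda)\Big|\int a_\nu\cdot\mathbf w\,e^{in\chi}dx\Big|^2 .
$$

Their difference is a quadratic form in $\mathbf w$, with a matrix kernel $\sum_nA(n,x,y)e^{in(\chi(x)-\chi(y))}$. With $d=\operatorname{dist}(x,y)\le\pi$,

$$
|\partial_n^jA|\le C_j\lambda^{-j}(\lambda^{-1/2}+\lambda^{1/2}d)(1+\lambda^{1/2}d)^j\le C_j\lambda^{-j-1/2}(1+\lambda d)^{1+j/2}.
$$

Summing by parts six times when $\lambda d\ge1$, we bound the kernel by $C\lambda^{1/2}(1+\lambda d)^{-2}$. Schur's test gives $|\Sigma-\Sigma_0|\le C\lambda^{-1/2}\|\mathbf w\|^2$.

The cross terms in $\Sigma_0$ cancel between the two signs of $\nu$. So $\Sigma_0$ controls $\sum_{\lambda/2\le n\le4\lambda}|c_n|^2$, where $c_n=\int Fb\,e^{in\chi}dx$, in each of the two cases

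$$
(F,b)=(\lambda^{1/2}h,\,e^{i\beta_2}),\qquad (F,b)=(f,\,\chi_xe^{i\beta_2}).
$$

Fourier inversion in the variable $\chi$ gives $F=\frac{\chi_x}{2\pi b}\sum_{n\in\mathbb Z}c_ne^{-in\chi}$, with $\|c\|_{\ell^2}\approx\|F\|$. If $m\in[\lambda,2\lambda)$ and $n\notin[\lambda/2,4\lambda]$, two integrations by parts give

$$
\Big|\int\frac{\chi_x}b\,e^{i(mx-n\chi)}dx\Big|\le C(\lambda+|n|)^{-2}.
$$

Since $F$ is real, it follows that $\|\Pi_\lambda F\|\le C\Sigma_0^{1/2}+C\lambda^{-1}\|F\|$. By (6) and (11),

$$
\|\Pi_\lambda\mathbf w\|\le C\lambda^{-1/2}\max_\nu|z_\nu|+C\lambda^{-1/4}\|\mathbf w\|\le C\lambda^{-s+1/8}\mathcal N .
$$

Finally, $\|\Pi_\lambda u\|_s\le C\lambda^{s-1/4}(\|\Pi_\lambda\mathbf w\|+\|Bh\|)$. This proves (5). $\blacksquare$

**Corollary 5.** Given $N,p\ge1$ and $\vartheta\in(0,1)$, the following holds for all large $s_0$, then all large $s$, then all small $\varepsilon$. Suppose that $u\in C([0,T];h^s)$ solves (1) and

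$$
T\le\varepsilon^{-N},\qquad\|u(0)\|_{s+4}\le\varepsilon,\qquad\sup_{[0,T]}\|u\|_{s_0}\le2\varepsilon. \tag{12}
$$

Then $\sup\|u\|_{s_0+p}\le C\varepsilon^{1-\vartheta}$, and $\sup\|u\|_s$ is bounded in terms of $\varepsilon$.

*Proof.* Take $\rho\ge4Np/\vartheta$, $s_0\ge s_1(\rho)$ and $s\ge\max(2s_0,4p/\vartheta)$. Proposition 4 gives $\|u\|_s\le C\varepsilon^{-Ns/\rho}$. Interpolation, with exponent $p/(s-s_0)\le2p/s$, gives

$$
\|u\|_{s_0+p}\le C\varepsilon^{1-2p/s-2Np/\rho}\le C\varepsilon^{1-\vartheta}.\qquad\blacksquare
$$

By the local theory, existence up to a time $T\le\varepsilon^{-N}$ is now reduced to improving the last bound in (12) to $3\varepsilon/2$.

## 4. Resonances

A *$j$-wave resonance* is a solution of

$$
\sum_{i=1}^j\sigma_in_i=0,\qquad\sum_{i=1}^j\sigma_i\omega_{n_i}=0,\qquad\sigma_i=\pm1,\quad n_i\in\mathbb Z\setminus\{0\}.
$$

There are no three-wave resonances, because $(a+b)^{3/2}>a^{3/2}+b^{3/2}$ for $a,b>0$.

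**Lemma 6.** Let $P$ be a fixed rational function with integer coefficients. If $P(\sqrt{|n_1|},\dots,\sqrt{|n_j|})$ is defined and nonzero, its modulus is at least $C^{-1}\max|n_i|^{-C}$.

*Proof.* The numerator is a nonzero algebraic integer with at most $2^j$ conjugates. Their product has modulus at least $1$. Each conjugate, and also the denominator, is bounded by $C\max|n_i|^C$. $\blacksquare$

**Lemma 7.** If rational numbers satisfy $a^2+b^2=c^2+d^2$ and $a^3+b^3=c^3+d^3$, then $\{a,b\}=\{c,d\}$.

*Proof.* Let $p=a+b$, $q=c+d$ and $S=a^2+b^2$. It suffices to show $p=q$. Suppose not. After scaling we may assume $p=r+3$ and $q=r-3$.

Since $2(a^3+b^3)=3Sp-p^3$, and likewise for $c,d$, we get $3S=p^2+pq+q^2$. Hence

$$
(a-b)^2=2S-p^2=r^2-6r-3,\qquad(c-d)^2=r^2+6r-3 .
$$

So $r\ne0$, and the product $r^4-42r^2+9$ is a square. The elliptic curve

$$
E:\quad y^2=x^3-42x^2+9x
$$

therefore has a rational point whose abscissa $r^2$ is a nonzero square. We show that it has none.

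We use descent by 2-isogeny [ST, Ch. III]. After rescaling $x$ by $4$, the isogenous curve is $E':y^2=x(x+9)(x+12)$. Let $A,A'\subset\mathbb Q^*/\mathbb Q^{*2}$ be the groups of square classes of abscissas of rational points, where $(0,0)$ is assigned the class of $9$ on $E$ and of $108$ on $E'$. Then

$$
A\subset\{\pm1,\pm3\},\qquad A'\subset\{\pm1,\pm2,\pm3,\pm6\},\qquad 2^{\operatorname{rank}E}=|A||A'|/4 .
$$

*On $E$,* real points have $x\ge0$. Suppose $x=3t^2\ne0$. The right side has odd $3$-adic valuation unless $t$ is a $3$-adic unit. In that case

$$
y^2=81t^2\Big(3\big(\tfrac{t^2-1}3\big)^2-4t^2\Big),
$$

and the bracket is $-1$ modulo $3$. This is impossible, so $|A|=1$.

*On $E'$,* suppose $x$ has odd $2$-adic valuation. The right side has odd valuation unless $x=2t$ with $t$ a $2$-adic unit. In that case

$$
y^2/4=t(t+6)(2t+9)\equiv(1+6t)(1+2t)\equiv5\pmod 8 .
$$

This is impossible, so $|A'|\le4$. Hence $E$ has rank zero.

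The torsion of $E$ injects into $E(\mathbb F_5)=\{O,(0,0),(3,\pm1)\}$. The only rational point of order two is $(0,0)$. Since $x(2P)=(x^2-9)^2/(4y^2)$, a point of order four would have $x=\pm3$. None of $0,\pm3$ is a nonzero square. $\blacksquare$

**Proposition 8.** Every four-wave resonance splits into two pairs, each with $n_i=n_j$ and $\sigma_i=-\sigma_j$.

*Proof.* Write $|n_i|=q_ia_i^2$, with $q_i$ squarefree and $a_i>0$. Square roots of distinct squarefree integers are linearly independent over $\mathbb Q$. So $\sum_{q_i=q}\sigma_ia_i^3=0$ for each $q$. The indices therefore form either two classes of size two or one class of size four.

*Two classes.* After relabeling, $|n_1|=|n_2|\ne|n_3|=|n_4|$, $\sigma_1=-\sigma_2$ and $\sigma_3=-\sigma_4$. The first resonance equation gives $|n_1-n_2|=|n_3-n_4|$. The two sides lie in $\{0,2|n_1|\}$ and $\{0,2|n_3|\}$, so both vanish.

*One class.* Put $b_i=\sigma_ia_i$ and $e_i=\operatorname{sgn}(\sigma_in_i)$. Then $\sum b_i^3=0$ and $\sum e_ib_i^2=0$. The $e_i$ cannot all agree. If exactly three agree, then after relabeling $b_4^2=b_1^2+b_2^2+b_3^2$. This gives $|b_4|^3>|b_1|^3+|b_2|^3+|b_3|^3$, a contradiction. So we may assume $e_1=e_2=-e_3=-e_4$. Lemma 7 gives $\{b_1,b_2\}=\{-b_3,-b_4\}$, which is the claim. $\blacksquare$

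## 5. Normal form and twist

### 5.1. The normal form

Write $u_n^+=u_n$, $u_n^-=\bar u_n$ and $I_n=|u_n|^2$. The Poisson bracket is

$$
\{F,P\}=-i\sum_n(F_{u_n}P_{\bar u_n}-F_{\bar u_n}P_{u_n}).
$$

For a monomial $\mathfrak m=\prod u_{n_i}^{\sigma_i}$ we have $\{\mathfrak m,H_2\}=-i\Delta\mathfrak m$, with $\Delta=\sum\sigma_i\omega_{n_i}$.

Call a homogeneous polynomial *regular* if its monomials satisfy $\sum\sigma_in_i=0$ and have coefficients bounded by $C\max|n_i|^C$. Call a homogeneous map regular if the same holds for its $n$-th component, with $\sum\sigma_in_i=n$, uniformly in $n$.

Brackets and compositions preserve regularity, since each contracted index is determined by the remaining ones. By Young's inequality, a regular map is given by a bounded multilinear map from $h^{q+d}$ to $h^q$ for all $q\ge0$, with $d$ independent of $q$.

Each $H_j$ is regular, by translation invariance, Lemma 3 and Cauchy's estimates. Its coefficients are real, because $H$ is real and invariant under $u_n\mapsto\bar u_n$.

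We perform three Birkhoff steps as *formal* power series. For $j=3,4,5$ in turn, let $\Theta_j$ be the sum of $ic\,\mathfrak m/\Delta$ over the terms $c\,\mathfrak m$ of the current Hamiltonian that have degree $j$ and $\Delta\neq0$. Then apply $\exp\{\cdot,\Theta_j\}$. Each $\Theta_j$ is regular by Lemma 6. The result is

$$
\tilde H=H_2+Z_4+Z_5+\sum_{j\ge6}\tilde H_j .
$$

All terms are regular and real valued, with real coefficients. The terms $Z_4$ and $Z_5$ contain only resonant monomials. By Proposition 8,

$$
Z_4=\tfrac12\sum_{n,m}\Gamma_{nm}I_nI_m,\qquad\Gamma_{nm}=\Gamma_{mn}\in\mathbb R,\qquad|\Gamma_{nm}|\le C\max(|n|,|m|)^C .
$$

Let $Y_j$ be the part of degree $j$ of the Hamiltonian vector field of $\tilde H$. Then $Y_2=0$, and

$$
(Y_1+Y_3)(v)_n=-i\Big(\omega_n+\sum_m\Gamma_{nm}|v_m|^2\Big)v_n .
$$

Fix $r\ge4$. Let $v=\Psi(u)$ be the formal map from the old variables to the new ones, truncated at degree $r$. The map

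$$
u\mapsto d\Psi(u)X(u)-\sum_{j\le r}Y_j(\Psi(u))
$$

is analytic with a finite loss of derivatives, and its Taylor series starts at degree $r+1$. Hence there is $d=d(r)$ such that, for every $q\ge0$, solutions that are small in $h^{q+d}$ satisfy

$$
\|v-u\|_q\le C\|u\|_{q+d}^2,\qquad\Big\|\dot v-\sum_{j\le r}Y_j(v)\Big\|_q\le C\|u\|_{q+d}^{r+1}. \tag{13}
$$

We take $d$ large enough that $Y_1,\dots,Y_r$ also map $h^{q+d}$ to $h^q$.

### 5.2. The frequency shifts

**Lemma 9.** Let $a=\max(|n|,|m|)$, $b=\min(|n|,|m|)$ and $\varsigma=\operatorname{sgn}(nm)$. Put $\alpha=\sqrt a$ and $\beta=\varsigma\sqrt b$. If $a\notin\{b,2b\}$, then

$$
\Gamma_{nm}=\frac{\varsigma\beta^3}\alpha\left[-\frac34\alpha^4+\alpha^3\beta+\frac{\alpha^2\beta^2-\beta^4}2-\frac{\alpha^4(\alpha^2+\beta^2)}{Q_1}+\frac{(\alpha-\beta)^2(\alpha+\beta)^4}{Q_2}\right],
$$

where $Q_1=3\alpha^2-2\alpha\beta+3\beta^2$ and $Q_2=3\alpha^2+4\alpha\beta+2\beta^2$.

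*Proof.* We need the coefficient of $I_nI_m$ in $H_4+\frac12\{H_3,\Theta_3\}$. Assume $|n|=a$.

*Contribution of $H_4$.* Insert into (3) the two-mode state

$$
\eta=A_1\cos\varphi_1+A_2\cos\varphi_2,\qquad\psi=A_1\sqrt a\sin\varphi_1+A_2\sqrt b\sin\varphi_2 .
$$

Here $\varphi_1=nx+\theta_1$, $\varphi_2=mx+\theta_2$ and $A_1^2A_2^2=4I_nI_m/\sqrt{ab}$. After averaging in $\theta_1,\theta_2$, the coefficient of $A_1^2A_2^2$ is

$$
\frac1{16}\sum_\pm|n\pm m|\,(a^{3/2}\pm b^{3/2})^2-\frac{a^4+b^4}8-\frac{3a^2b^2}{16}
=\frac{ab^3-b^4+2\varsigma a^{3/2}b^{5/2}}8-\frac{3a^2b^2}{16}.
$$

This gives the polynomial terms in the bracket.

*Contribution of $H_3$.* Consider a cubic monomial with $\sum\sigma_in_i=0$, whose indices have distinct moduli $k_1,k_2,k_1+k_2$. By (3), its coefficient $c$ in $H_3$ satisfies

$$
2c^2=(k_1k_2)^{5/2}(k_1+k_2)^{-1/2}.
$$

Terms of $\frac12\{H_3,\Theta_3\}$ that depend only on the actions come from bracketing a monomial with its conjugate. The pair $c(\mathfrak m+\bar{\mathfrak m})$ contributes

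$$
-\frac{c^2}\Delta\sum_i\sigma_i\,\partial_{I_{n_i}}(I_{n_1}I_{n_2}I_{n_3}).
$$

The pairs that produce $I_nI_m$ are represented by $u_nu_m^\sigma u_l^{\sigma'}$, with $\sigma'l=-(n+\sigma m)$. Summing over $\sigma'$ gives

$$
\frac{2c^2\omega_l}{(\omega_n+\sigma\omega_m)^2-\omega_l^2}.
$$

For $\sigma=\varsigma$ we have $|l|=a+b$. The numerator is $(ab)^{5/2}(a+b)$ and the denominator is $-ab\,Q_1$.

For $\sigma=-\varsigma$ we have $|l|=a-b$. The numerator is $b^{5/2}(a-b)^4/\alpha$ and the denominator is $b(\alpha-\beta)^2Q_2$.

These are the last two terms. $\blacksquare$

For a finitely supported integer vector $k=(k_n)\ne0$, put $|k|=\sum|k_n|$ and $\mu(k)=\max\{|n|:k_n\ne0\}$.

**Proposition 10 (twist).** Let $L\ge1$ and $M=(3L+1)(4L+9)$. There is $C_L$ such that, for each $k$ with $0<|k|\le L$, some $m\in\{1,\dots,M\}$ satisfies

$$
\Big|\sum_nk_n\Gamma_{nm}\Big|\ge C_L^{-1}\mu(k)^{-C_L}.
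$$

*Proof.* Divide $\{1,\dots,M\}$ into $3L+1$ intervals of $4L+9$ consecutive integers. One interval avoids all the numbers $|n|/2,|n|,2|n|$ with $k_n\ne0$. On this interval, Lemma 9 gives $\sum k_n\Gamma_{nm}=P(\sqrt m)$ for a single rational function $P(z)$. Multiplying $P$ by $z$ and by the factors $Q_1Q_2$ for all $n$ in the support of $k$ gives a polynomial of degree at most $4L+8$.

We claim that $P\not\equiv0$. Whether $|n|$ lies above or below the interval,

$$
Q_1=3z^2-2\operatorname{sgn}(n)\sqrt{|n|}\,z+3|n| .
$$

So the $n$-th summand has a pole at

$$
z_n=\tfrac13\sqrt{|n|}\,\big(\operatorname{sgn}n+2\sqrt2\,i\big),
$$

since its numerator $|n|^{3/2}z^3(z^2+|n|)$ does not vanish there. Different $n$ give different $z_n$. The roots of every $Q_2$ satisfy $|\operatorname{Im}z/\operatorname{Re}z|=1/\sqrt2$, whereas this ratio is $2\sqrt2$ at $z_n$. So the pole cannot cancel, which proves the claim.

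It follows that $P(\sqrt m)\ne0$ for one of the $4L+9$ integers in the interval. As a rational function of $\sqrt m$ and the $\sqrt{|n|}$, this number has one of finitely many forms, depending only on $L$. Lemma 6 finishes the proof. $\blacksquare$

## 6. Proofs of the theorems

### Proof of Theorem 2

Order a five-wave resonance so that $|n_1|\ge\dots\ge|n_5|$. Then $|n_1|\le4|n_2|$. We claim that also $|n_1|\le9|n_3|^3$.

If $\sigma_1\omega_{n_1}+\sigma_2\omega_{n_2}\ne0$, its modulus lies between $|n_1|^{1/2}$ and $3|n_3|^{3/2}$, which gives the claim. Otherwise $\sigma_1=-\sigma_2$ and $n_1=\pm n_2$. The case $n_1=n_2$ would leave a three-wave resonance. So $n_1=-n_2$, and $2|n_1|\le3|n_3|$.

Thus $|n_1|^{2s_0+C}\le C'|n_1|^{s_0}|n_2|^{s_0}|n_3|^{3C}$ on the monomials of $Z_5$. For large $s_0$, Young's inequality gives

$$
\big|\{\|v\|_{s_0}^2,Z_5\}\big|\le C\|v\|_{s_0}^5 .
$$

Take $r=4$, and assume (12) with $N=3$. Apply Corollary 5 with $p=2d$ and $\vartheta=1/10$. The field $Y_1+Y_3$ preserves $\|v\|_{s_0}$, so (13) yields

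$$
\|v-u\|_{s_0}\le C\varepsilon^{1.8},\qquad\frac d{dt}\|v\|_{s_0}^2\le C\varepsilon^5+C\varepsilon\cdot\varepsilon^{4.5}.
$$

For $T\le c\varepsilon^{-3}$ with $c$ small, this gives $\|u\|_{s_0}\le3\varepsilon/2$ and closes the bootstrap. $\blacksquare$

### Proof of Theorem 1

Set $r=N+3$, $J=3N$ and $L=J(r+1)$. Take $M$ and $C_L$ from Proposition 10, and put $\tau=C_L+L+2$. Define $\mathcal D_N(\gamma)$ as the set of $\phi$ such that

$$
\Big|\sum_{n,m}k_n\Gamma_{nm}|\phi_m|^2\Big|\ge\gamma\,\mu(k)^{-\tau}\quad\text{whenever }0<|k|\le L\text{ and }k\cdot\omega=0. \tag{14}
$$

The series converges when $s_*$ is large.

**Part (b).** Lebesgue measure in the variable $\phi_m$ is $\frac12\,d|\phi_m|^2\,d(\arg\phi_m)$. By Proposition 10 and Fubini's theorem, the condition for a given $k$ fails on a set of measure at most $C_{N,R}\,\gamma\,\mu(k)^{C_L-\tau}$. At most $(4\mu+1)^L$ vectors have $\mu(k)=\mu$. The sum over $\mu$ converges, which proves (b).

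**Part (a).** Assume (12). Constants $C$ may depend on $N,s_0,s$.

**Step 1. Reduction to finitely many modes.** Choose $C_1$ larger than $rd$, $\tau$, the growth exponent of $\Gamma$, and the exponents that Lemma 6 gives for $k\cdot\omega$ with $|k|\le L$. This choice depends only on $N$. Put

$$
K=\varepsilon^{-1/(100C_1)},\qquad\text{so that}\quad K^{C_1}=\varepsilon^{-0.01}.
$$

Apply Corollary 5 with $p=2d+100C_1(N+2)$ and $\vartheta=1/(r+1)$. This determines $s_*$. By (13), $\|v\|_{s_0+p-d}\le1$, and hence

$$
\|\Pi_{>K}v\|_{s_0+d}\le\varepsilon^{N+2}.
$$

Let $\zeta=\varepsilon^{-1}\Pi_{\le K}v$. Using (13) again,

$$
\|\zeta-u/\varepsilon\|_{s_0}\le C\varepsilon^{1/2},\qquad\dot\zeta=\mathcal L(\zeta)+\mathcal P(\zeta)+e(t),\qquad\|e\|_{s_0}\le C\varepsilon^{N+1}, \tag{15}
$$

where

$$
\mathcal L(\zeta)_n=-i\Big(\omega_n+\varepsilon^2\sum_{|m|\le K}\Gamma_{nm}|\zeta_m|^2\Big)\zeta_n,\qquad\mathcal P=\sum_{j=4}^r\varepsilon^{j-1}\Pi_{\le K}Y_j .
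$$

**Step 2. Complex domains.** Treat $\zeta$ and $\bar\zeta$ as independent variables $(\zeta,\zeta^*)$, with norm $\max(\|\zeta\|_{s_0},\|\zeta^*\|_{s_0})$ and actions $I_n=\zeta_n\zeta_n^*$. We regard $\mathcal L$ and $\mathcal P$ as derivations on holomorphic functions. On the ball of radius $2$, the vector field $\mathcal P$ has norm at most $C\varepsilon^3K^{rd}\le C\varepsilon^{2.99}$.

Let $\varrho=\varepsilon^{0.3}$ and

$$
\mathcal S=\Big\{(\zeta,\bar\zeta):\ \sum_{|n|\le K}|n|^{2s_0}\big||\zeta_n|^2-|\phi_n|^2\big|\le\varrho\Big\}.
$$

Let $\mathcal U_j$ be the open complex neighborhood of $\mathcal S$ of radius $\varrho/(j+1)$. These sets lie in the ball of radius $2$. They are invariant under the swap $\mathcal R(\zeta,\zeta^*)=(\zeta^*,\zeta)$ and under the rotations

$$
(\zeta_n,\zeta_n^*)\mapsto(e^{i\theta_n}\zeta_n,e^{-i\theta_n}\zeta_n^*).
$$

For $F$ holomorphic on $\mathcal U_j$, let $F^{(k)}$ be its $k$-th Fourier component under these rotations. Then $\sup|F^{(k)}|\le\sup|F|$, and

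$$
\mathcal LF^{(k)}=-i\,d_kF^{(k)},\qquad d_k=k\cdot\omega+\varepsilon^2\sum_{|n|,|m|\le K}k_n\Gamma_{nm}I_m .
$$

We claim that

$$
|d_k|\ge\tfrac12\varepsilon^{2.26}\quad\text{on }\mathcal U_0,\qquad\text{for }0<|k|\le L,\ \mu(k)\le K. \tag{16}
$$

If $k\cdot\omega\ne0$, Lemma 6 gives $|k\cdot\omega|\ge c\varepsilon^{0.01}$, while the second term of $d_k$ is $O(\varepsilon^{1.99})$.

If $k\cdot\omega=0$, the sum in (14) has modulus at least $\varepsilon^{1/4}K^{-\tau}\ge\varepsilon^{0.26}$. Dropping the modes $|m|>K$ changes it by $O(K^{C_1-2s})$, which is $O(\varepsilon)$ for large $s$. Replacing $|\phi_m|^2$ by $I_m$ changes it by $O(K^{C_1}\varrho)=O(\varepsilon^{0.29})$. This proves (16).

**Step 3. Modified actions.** Call $F$ *even* if $F\circ\mathcal R=F$, and *odd* if $F\circ\mathcal R=-F$. The derivations $\mathcal L$ and $\mathcal P$ are Poisson brackets with even functions, because $\tilde H$ is real with real coefficients. Since $\mathcal R$ reverses the bracket, both derivations exchange even and odd functions.

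An odd function $F$ has $F^{(0)}=0$. Indeed, a real point and its image under $\mathcal R$ lie on the same rotation orbit, so $F^{(0)}$ vanishes at real points. The set $\mathcal U_j$ is a union of balls with real centers, so $F^{(0)}$ vanishes identically.

Fix $|n|\le K$ and let $F_0=|n|^{2s_0}I_n$. For $0\le j<J$ define

$$
F_{j+1}=\sum_{k\ne0}\frac{(\mathcal PF_j)^{(k)}}{i\,d_k}.
$$

We show by induction that $F_j$ is even, has only components with $|k|\le j(r+1)$, and satisfies

$$
\sup_{\mathcal U_j}|F_j|\le C\varepsilon^{0.4j}. \tag{17}
$$

This is clear for $j=0$. Assume it for $j$. Then $\mathcal PF_j$ is odd and has only components with $|k|\le(j+1)(r+1)\le L$. Its zero component vanishes, so

$$
\mathcal LF_{j+1}=-\mathcal PF_j .
$$

The swap exchanges the components $k$ and $-k$, and $d_{-k}=-d_k$. Hence $F_{j+1}$ is even.

The sum defining $F_{j+1}$ has at most $(4K+1)^L\le C\varepsilon^{-0.01}$ terms. Cauchy's estimate and (16) give

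$$
\sup_{\mathcal U_{j+1}}|F_{j+1}|\le C\,\varepsilon^{-0.01}\,\varepsilon^{-2.26}\,\varrho^{-1}\,\varepsilon^{2.99}\sup_{\mathcal U_j}|F_j|=C\varepsilon^{0.42}\sup_{\mathcal U_j}|F_j| .
$$

This completes the induction.

Now put $F=\sum_{j=0}^JF_j$. Since $\mathcal LF_0=0$, the sum telescopes to $(\mathcal L+\mathcal P)F=\mathcal PF_J$. By (17) and Cauchy's estimate, on $\mathcal S$ and uniformly in $n$,

$$
|F-F_0|\le C\varepsilon^{0.4},\qquad\|dF\|\le C\varepsilon^{-0.3},\qquad|(\mathcal L+\mathcal P)F|\le C\varepsilon^{2+1.2N}.
$$

**Step 4. Conclusion.** By (15), $\|\zeta(0)-\phi\|_{s_0}\le C\varepsilon^{1/2}$, so $\zeta(0)\in\mathcal S$. As long as $\zeta(t)\in\mathcal S$, Step 3 and (15) give

$$
\Big|\frac d{dt}F(\zeta(t))\Big|\le C\varepsilon^{N+0.7}.
$$

For $t\le\varepsilon^{-N}$, each weighted action $F_0$ therefore changes by at most $C\varepsilon^{0.4}$. Summing over at most $2K$ modes,

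$$
\sum_{|n|\le K}|n|^{2s_0}\big||\zeta_n(t)|^2-|\phi_n|^2\big|\le C\varepsilon^{0.39}<\varrho/2 .
$$

By continuity, $\zeta$ stays in $\mathcal S$ on $[0,T]$. The first bound in (15), at times $0$ and $t$, now gives

$$
\sum_n|n|^{2s_0}\big||u_n(t)|^2-|u_n(0)|^2\big|\le C\varepsilon^{2.39}\le\varepsilon^{2+1/3}.
$$

In particular $\|u(t)\|_{s_0}\le3\varepsilon/2$. This closes the bootstrap (12), so the solution exists up to time $\varepsilon^{-N}$ and satisfies (2). $\blacksquare$
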